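\documentclass[letterpaper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\E{{\mathbb E}} \def\P{{\mathbb P}}
\def\G{{\mathcal G}} \def\F{{\mathcal F}} \def\K{{\mathcal K}} \def\T{{\mathcal T}}
\def\M{{\mathcal M}} \def\I{{\mathcal I}} \def\1{{\bf 1}}
\def\<{\langle} \def\>{\rangle} \def\eps{\varepsilon}

\begin{document}
\allowdisplaybreaks
\title{\Large\bf Exact segregation law for planar annihilating random walks\\
with sources, and a Monge--Amp\`ere renormalization flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
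We determine the long time behavior of two species of random walks on $\Z^2$ that are injected at equal rates and annihilate each other, for arbitrary positive jump rates. The occupation numbers, divided by $\sqrt{\log t}$, have a limit law. When the jump rates differ, the limit of the difference of the two species is not Gaussian, and the faster species holds the majority at more than half of the sites. This fraction and the constant in the growth of the density are computed by quadrature. These results follow from a weak coupling limit theorem for the critical quasilinear system $du=\Delta\nabla W(u)\,dt+\sigma\,d\beta$, whose potential is renormalized by the flow $\partial_qW=\frac12\log\det D^2W$. The main step is to show that the equation for the two-point correlation function holds in each frequency band, conditionally on the lower frequencies.
\end{abstract}

\tableofcontents

\section{Introduction}

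The reaction $A+B\to\emptyset$ between diffusing particles is a basic model for the recombination of electrons with holes, and of vacancies with interstitials in an irradiated crystal. In low dimensions the reactants \emph{segregate}: diffusion is too slow to remove random imbalances between them, and space splits into regions occupied by a single species \cite{OZ,TW,BL}.

We consider this reaction under steady pumping. The lattice $\Z^2$ is empty at time $0$. At each site, particles of each type are injected at rate $\kappa$. They perform independent random walks with diffusivities $D_A$ and $D_B$, and particles of opposite types on the same site annihilate. One asks how fast the density $\rho(t)$ of each species grows, and how the two species share the plane.

These questions have been studied in physics since the 1980s \cite{AK,LWK}; see \cite{VSOP} for a recent treatment. When $D_A=D_B=D$, the difference $\eta$ of the two occupation numbers has a linear drift. Dimension two is then marginal for segregation, and treating $\eta$ as a Gaussian field gives $\rho(t)\sim(\kappa\log t/(8\pi^2D))^{1/2}$. When $D_A\ne D_B$, the drift of $\eta$ is essentially $\Delta\varphi(\eta)$ with
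\begin{equation}\label{E:phi}
\varphi(\xi)=D_A\xi^+-D_B\xi^- ,
\end{equation}
and the equations for the correlation functions no longer close. Simulations without sources show that unequal mobilities make the segregation asymmetric \cite{ArK}. The rigorous results for unequal rates that we know of \cite{CRS,JJLS} also concern systems without sources, and on $\Z^2$ they give lower bounds on the density. To our knowledge, neither the growth constant nor the limit law for the pumped system has been found before, even heuristically.

In this paper we find both, for all positive $D_A$, $D_B$ and all reaction rates (Theorem \ref{T:particles} and Corollary \ref{C:constants}). The difficulty is that all length scales between $1$ and $\sqrt t$ contribute equally to $\eta$, and the nonlinearity couples them. We are thus led to the equation
\begin{equation}\label{E:SPDEintro}
du=\Delta\varphi(u)\,dt+\sigma\,d\beta,\qquad \varphi=\nabla W_0,
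\end{equation}
with additive white noise in its critical dimension two. We allow $u$ to take values in $\R^n$, and $W_0$ to be any uniformly convex potential with bounded Hessian. Theorem \ref{T:SPDE} shows that, on times of order $T$ with $\sigma^2\log T$ of order one, the one-point and two-point laws of $u$ are those of a diffusion whose coefficients solve
\begin{equation}\label{E:flow}
\partial_qW=\tfrac12\log\det D^2W,\qquad W(0,\cdot)=W_0 .
\end{equation}
Here $q$ is the logarithm of the scale, suitably normalized. Up to constants, \eqref{E:flow} is the K\"ahler--Ricci flow for potentials that depend only on the real parts of the coordinates. For $n=1$, the effective diffusivity $H=W''$ solves the logarithmic diffusion equation $\partial_qH=\frac12(\log H)''$.

The scalar equation \eqref{E:SPDEintro} has its own history. Pavlik \cite{Pa} proposed it, with a quadratic nonlinearity, as a model of surface growth. Antonov and Vasil'ev \cite{AV} observed that its renormalization involves infinitely many couplings, and computed the one-loop counterterm. Antonov and Kakin \cite{AKa} treated an anisotropic variant and asked for a renormalization group equation for the nonlinearity as a whole. For the isotropic model, Theorem \ref{T:SPDE} gives such an equation and proves that it is exact in the weak coupling limit.

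Rigorous weak coupling limits in two dimensions are known for the linear multiplicative heat equation \cite{CSZ} and for the anisotropic KPZ equation \cite{CET}. The closest earlier work is that of Dunlap and Gu \cite{DGu}, continued in \cite{DGr,CD}. They treat semilinear equations $du=\frac12\Delta u\,dt+\sigma(u)\,d\beta$, and describe the pointwise statistics by a forward-backward stochastic differential equation in the logarithmic scale, with multipoint laws given by branching copies. Our limit has the same architecture. In those papers the nonlinearity sits in the noise, and the solution is a martingale along the heat flow. In \eqref{E:SPDEintro} it sits in the highest order term, and a different argument is needed. We reveal the noise by frequency shells, as was done for a linear homogenization problem in \cite{CMOW}. We also use Meyers' perturbation argument \cite{Me}, and the idea of identifying a forward-backward system through a smooth solution of its PDE \cite{MPY}.

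Our method needs ellipticity, so it does not cover an immobile species or a polynomial $\varphi$. For systems ($n\ge2$) we obtain convergence only after averaging over time. The results on the particle system hold at fixed times.

\section{Notations}

The following symbols are used throughout.

\medskip
\begin{tabular}{ll}
$\nabla_ef(x)$, $\Delta f(x)$ & $f(x+e)-f(x)$ and $\sum_{|e|=1}\nabla_ef(x)$, for $f$ on $\Z^2$\\
$\omega(k)$ & $4-2\cos k_1-2\cos k_2$, the symbol of $-\Delta$; note $\omega(k)\asymp|k|^2$\\
$\int\cdots dk$ & integral over $[-\pi,\pi]^2$ for the normalized Lebesgue measure\\
$p_s(x)$ & the kernel of $e^{s\Delta}$\\
$\xi^\pm$ & $\max\{\pm\xi,0\}$\\
$v\otimes w$, $S:S'$ & the matrix $(v_iw_j)$, and $\sum_{i,j}S_{ij}S'_{ij}$\\
$|S|$, $I$ & Hilbert--Schmidt norm of a matrix, and the identity matrix\\
$\<f\>$ & $T^{-1}\int_0^T\E f(t,0)\,dt$, for a random field $f(t,x)$\\
$\|f\|_r$, $\|f\|$ & $\<|f|^r\>^{1/r}$ and $\|f\|_2$
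\end{tabular}

\medskip
A random field is called \emph{stationary} if $f(t,x)=f(t,0)\circ\tau_x$, where $\tau$ is a measure preserving action of $\Z^2$ on the probability space $\Omega$. No stationarity in time is implied. Through this action, $\Delta$ is a bounded non-positive self-adjoint operator on $L^2(\Omega)$, and $e^{s\Delta}$ is a contraction on every $L^r(\Omega)$.

\section{Model description and assumptions}

\begin{assumption}[Particle system]\label{A:rates}
$D_A,D_B,\kappa\in(0,\infty)$ and $K\in(0,\infty]$.
\end{assumption}

Let $A_t(x)$ and $B_t(x)$ be the occupation numbers, with $A_0=B_0=0$. Each of them increases by one at rate $\kappa$. Each $A$-particle jumps to each neighboring site at rate $D_A$, and each $B$-particle at rate $D_B$. A pair is removed from $x$ at rate $KA_t(x)B_t(x)$. If $K=\infty$, pairs are removed instantly.

We use the usual basic coupling. Every possible transition has its own unit Poisson measure on $(0,\infty)^2$, and occurs at an atom $(t,\zeta)$ when $\zeta$ is at most its current rate. For two systems driven by the same measures, put $\mathsf D=|A-A'|+|B-B'|$. A jump made in only one system lowers $\mathsf D$ by one at the departure site, and raises it by at most one at the arrival site. An annihilation in only one system does not raise $\mathsf D$, since $AB>A'B'$ forces $A>A'$ or $B>B'$. Instantaneous removal of pairs does not raise it either. Hence
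\begin{equation}\label{E:L1}
\partial_t\E\mathsf D\le D_A\Delta\E|A-A'|+D_B\Delta\E|B-B'|+(\text{rate of unshared injections}).
\end{equation}
If the sources are restricted to a finite box, the system has finitely many particles. By \eqref{E:L1} and Gronwall's inequality, these finite systems converge as the box grows, and the limit defines our process. It is stationary. Its occupation numbers are stochastically dominated by those without annihilation, which are Poisson$(\kappa t)$.

Put $\eta=A-B$ and $\mu=A\wedge B$. With $\varphi$ as in \eqref{E:phi},
\begin{equation}\label{E:eta}
\eta_t=\int_0^t\Delta\varphi(\eta_s)\,ds+(D_A-D_B)\int_0^t\Delta\mu_s\,ds+N_t+\M_t .
\end{equation}
Here $N_t(x)$ is the difference of the two injection processes at $x$, and $\M_t(x)=\sum_{y\sim x}(\M^{yx}_t-\M^{xy}_t)$. The martingale $\M^{xy}$ is the compensated number of $A$-jumps minus $B$-jumps from $x$ to $y$. These martingales are orthogonal, with brackets $\int_0^t(D_AA_s(x)+D_BB_s(x))\,ds$. Since $\E\eta_t=0$, both species have the same density $\rho(t)=\E A_t(0)=\E B_t(0)$.

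We next describe the Gaussian model.

\begin{assumption}[Potential]\label{A:W}
$W_0\in C^1(\R^n)$, and there are $0<\lambda\le\Lambda$ such that $W_0-\frac\lambda2|\cdot|^2$ and $\frac\Lambda2|\cdot|^2-W_0$ are convex. We write $\varphi=\nabla W_0$.
\end{assumption}

The function \eqref{E:phi} is of this form. Let $(\beta(\cdot,x))_{x\in\Z^2}$ be independent standard Brownian motions in $\R^n$, let $m\in\R^n$, and let $u$ solve
\begin{equation}\label{E:SPDE}
u(t,x)=m+\int_0^t\Delta\varphi(u)(s,x)\,ds+\sigma\beta(t,x).
\end{equation}
The drift is Lipschitz on the weighted space $\ell^2(\Z^2,(1+|x|)^{-3})$. So the equation has a unique pathwise solution in this space, which depends continuously on the noise. It is stationary and has moments of all orders.

\begin{assumption}[Scaling]\label{A:scale}
As $T\to\infty$, the noise strength $\sigma=\sigma_T$ and the sites $x_T\in\Z^2$ satisfy
$$\frac{\sigma_T^2\log T}{8\pi}\to Q\in(0,\infty),\qquad \frac{\log(1+|x_T|^2)}{\log T}\to\alpha\in[0,1].$$
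\end{assumption}

\section{Renormalization flow}

The flow \eqref{E:flow} has been studied in geometric analysis; see \cite{HW}. Our initial data need not be $C^2$, so we derive what we need from standard parabolic theory.

\begin{prop}\label{P:flow}
Under Assumption \ref{A:W}, equation \eqref{E:flow} has a unique solution that is continuous on $[0,\infty)\times\R^n$, is smooth for $q>0$, and has Hessian between two positive multiples of $I$. Put $\Phi=\nabla W$ and $H=D^2W$. All derivatives of $\Phi$ of order at least one are bounded on $[\eps,Q]\times\R^n$ for every $\eps>0$, and $\sup|\Phi(\eps,\cdot)-\varphi|\le C\sqrt\eps$.
\end{prop}

\begin{proof}
Let $\lambda'=\lambda^n\Lambda^{1-n}$. Choose a smooth concave function $\ell$ on $\R$ that equals $\log$ on $[\lambda',\Lambda]$ and has derivative between two positive constants. Then $F(S)=\frac12\operatorname{tr}\ell(S)$ is smooth, concave and uniformly elliptic. The functions $W_0+\frac n2q\log\lambda$ and $W_0+\frac n2q\log\Lambda$ are a viscosity subsolution and supersolution of $\partial_qW=F(D^2W)$. Dirichlet problems on growing cylinders therefore have solutions between them \cite{CIL}.

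By the Evans--Krylov theorem \cite{Wa} and Schauder estimates, a bounded viscosity solution of this equation is smooth, with interior bounds on all derivatives in terms of $F$ and its supremum norm. Passing to the limit gives an entire solution $W$ between the two barriers. After subtracting the tangent plane of $W_0$ at $\xi$, it is bounded on $[0,Q+1]\times\{|\cdot-\xi|\le1\}$, uniformly in $\xi$. This gives the derivative bounds.

We now use the maximum principle for functions bounded on time strips. Applied to $W(q+s,\xi)-W(q,\xi)$, it gives $n\log\lambda\le2\partial_qW\le n\log\Lambda$. By concavity of $F$, the second difference $W(q,\xi+v)+W(q,\xi-v)-2W(q,\xi)$ is a subsolution of the linearized equation. Hence it is at most $\Lambda|v|^2$, and $H\le\Lambda I$. The least eigenvalue $h$ of $H$ then satisfies $\ell(h)\ge n\log\lambda-(n-1)\log\Lambda$, that is, $h\ge\lambda'$. So $W$ solves \eqref{E:flow}.

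The difference of two solutions in the stated class is bounded on time strips and solves a linear parabolic equation. This gives uniqueness. Finally, $W(\eps,\cdot)-W_0$ is $O(\eps)$ and has a uniformly Lipschitz gradient, so its gradient is $O(\sqrt\eps)$.
\end{proof}

After decreasing $\lambda$, we assume from now on that $\lambda I\le H\le\Lambda I$. Differentiating \eqref{E:flow} gives, component by component,
\begin{equation}\label{E:Phi}
\partial_q\Phi=\tfrac12H^{-1}:D^2\Phi .
\end{equation}

\begin{definition}\label{D:Xi}\rm
Let $\mathsf b,\mathsf b'$ be standard Brownian motions in $\R^n$ that coincide up to time $(1-\alpha)Q$ and have independent increments afterwards. Let $\Xi$ solve
$$d\Xi_s=H(Q-s,\Xi_s)^{-1/2}\,d\mathsf b_s,\qquad \Xi_0=m,\quad 0\le s<Q,$$
and let $\Xi'$ solve the same equation driven by $\mathsf b'$. Both are martingales bounded in $L^2$, and we denote their limits by $\Xi_Q$ and $\Xi'_Q$.
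\end{definition}

By \eqref{E:Phi}, $\Phi(Q-s,\Xi_s)$ is a martingale. Therefore
\begin{equation}\label{E:meanphi}
\E\varphi(\Xi_Q)=\Phi(Q,m).
\end{equation}

\section{Main results and key ideas}

\subsection{Main results}

\begin{thm}[Segregation law]\label{T:particles}
Suppose Assumption \ref{A:rates} holds, and let $x_t\in\Z^2$ satisfy $\log(1+|x_t|^2)/\log t\to\alpha\in[0,1]$. Let $\Xi,\Xi'$ be as in Definition \ref{D:Xi}, with $\varphi$ given by \eqref{E:phi}, $Q=1$ and $m=0$. Put $s_t=\sqrt{\kappa\log t/(4\pi)}$. Then for every Lipschitz function $f$ on $\R^4$,
$$\lim_{t\to\infty}\E f\Big(\frac{A_t(0)}{s_t},\frac{B_t(0)}{s_t},\frac{A_t(x_t)}{s_t},\frac{B_t(x_t)}{s_t}\Big)
=\E f\big(\Xi_1^+,\,\Xi_1^-,\,(\Xi'_1)^+,\,(\Xi'_1)^-\big).$$
In particular, the limit does not depend on the reaction rate $K$.
\end{thm}

If $D_A=D_B=D$, then $\Xi_1$ is centered Gaussian with variance $1/D$, which recovers the formula in the Introduction. To describe the other cases, define for $\theta\in(0,1)$
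$$k_\theta(z)=\Big(1-\theta^2\,\frac{1-e^{-z^2}}{z^2}\Big)^{1/2},\qquad
\I_\theta(z)=\int_{-\infty}^z\frac{2\theta e^{-v^2/2}}{k_\theta(v)}\,dv .$$

\begin{cor}[Explicit constants]\label{C:constants}
Suppose $D_A>D_B$. There is a unique $\theta\in(0,1)$ with $\I_\theta(\infty)=\log(D_A/D_B)$, and
\begin{align}
\lim_{t\to\infty}\frac{\rho(t)}{\sqrt{\log t}}&=\frac{\theta}{D_A-D_B}\sqrt{\frac{\kappa D_B}{\pi}}\;\exp\Big(\frac{\I_\theta(\theta)-\theta^2}{2}\Big),\label{E:rho}\\
\lim_{t\to\infty}\P\big(A_t(0)>B_t(0)\big)&=\frac{\I_\theta(\theta)}{\I_\theta(\infty)}\in\Big(\frac12,1\Big).\label{E:frac}
\end{align}
Moreover, $\Xi_1$ has no atom at $0$ and is not Gaussian.
\end{cor}

\begin{remark}\rm
The case $\alpha=0$ shows that two sites at distance $t^{o(1)}$ are dominated by the same species with probability tending to one. The two species are equally numerous, so \eqref{E:frac} says that the faster one is spread more thinly over a larger territory. For nearly equal rates, the fraction in \eqref{E:frac} is $\frac12+\frac1{4\pi}\log(D_A/D_B)$ to first order.
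\end{remark}

Theorem \ref{T:particles} is deduced from the following result.

\begin{thm}[Weak coupling limit]\label{T:SPDE}
Suppose Assumptions \ref{A:W} and \ref{A:scale} hold, and let $u$ solve \eqref{E:SPDE} with $\sigma=\sigma_T$. For every continuous $f$ on $\R^{2n}$ of at most quadratic growth,
$$\lim_{T\to\infty}\frac1T\int_0^T\E f\big(u(t,0),u(t,x_T)\big)\,dt=\E f(\Xi_Q,\Xi'_Q).$$
\end{thm}

By \eqref{E:meanphi}, we get in particular $\<\varphi(u)\>\to\Phi(Q,m)$. Thus $\Phi(Q,\cdot)$ is the effective nonlinearity at scale $\sqrt T$.

\subsection{Idea of proof}

We split the noise into $J$ frequency bands of equal logarithmic width, and reveal them from low to high frequency. Let $X^j$ and $Y^j$ be the conditional expectations of $u$ and $\varphi(u)$ given the first $j$ bands. These are martingales in $j$. Their increments $w$ and $y$ satisfy an exact \emph{linear} equation $dw=\Delta y\,dt+\sigma\,d\beta^j$.

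The evolution of the two-point correlation function of $w$, tested against a Green function, then yields
\begin{equation}\label{E:key}
\E[\,w\otimes y+y\otimes w\mid\text{lower bands}\,]\approx2\delta I,\qquad \delta=Q/J .
\end{equation}
This is one equation for two unknown fields. It would close if $y\approx Hw$, that is, if the fluctuation of the flux could be replaced by a multiple of the fluctuation of the density, as in the Boltzmann--Gibbs principle \cite{BR}. We do not prove such a replacement beforehand. We show that \eqref{E:key} and the terminal condition $Y^J=\varphi(X^J)$ force it, with $H$ given by the flow \eqref{E:flow}.

\medskip\noindent\textbf{Outline of proof.}
\begin{enumerate}
\item[] Step 1\; The solution is a Lipschitz function of the linear solution; see Lemma \ref{L:stab}.
\item[] Step 2\; The lower bands produce slowly varying fields, while the increments have small spatial averages; see Lemmas \ref{L:slow} and \ref{L:avg}.
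\item[] Step 3\; The identity \eqref{E:key} holds as $T\to\infty$; see Proposition \ref{P:key}.
\item[] Step 4\; It implies $y\approx Hw$; see Lemma \ref{L:BG}. This leads to Theorem \ref{T:SPDE}.
\item[] Step 5\; The particle system is close to \eqref{E:SPDE}, and \eqref{E:L1} removes the time average; see Section \ref{S:particles}.
\item[] Step 6\; For the nonlinearity \eqref{E:phi}, the flow is solved explicitly; see Section \ref{S:constants}.
\end{enumerate}

\section{Proofs}

\textbf{Convention.} Constants $C$ may depend on the model, on $Q$ and on the test function, but not on $T$ or $J$. We always let $T\to\infty$ first, with $J$ fixed. Inequalities are meant for large $T$, and $o(1)$ refers to this limit.

\subsection{Preliminaries}

We use the standard bound $p_s(x)\le C/(1+s+|x|^2)$. Since $\omega(k)=|k|^2+O(|k|^4)$, we also have, for $0<a<a'\le8$ and $s>0$,
\begin{gather}
\int_{\omega>a}\frac{dk}{\omega^2}\le\frac Ca,\qquad
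\int_{a<\omega\le a'}\frac{dk}{\omega}=\frac1{4\pi}\log\frac{a'}a+O(1),\label{E:F1}\\
\int_{\omega\le a}\Big(s\wedge\frac1\omega\Big)dk\le C\big(1+\log(1+as)\big).\label{E:F2}
\end{gather}

Put $c=(\lambda+\Lambda)/2$. For a field $R$ with $R(0)=0$, let $Z[R]$ solve $Z=\int_0^\cdot c\Delta Z\,ds+R$. Thus $Z[R](t)=\int_0^te^{c(t-s)\Delta}dR(s)$. The It\^o isometry gives, for $0\le h\le T$,
\begin{equation}\label{E:short}
\|Z[\beta(\cdot\wedge h)]\|^2\le\frac{nh}T\int_0^Tp_{2cs}(0)\,ds\le C\,\frac hT\log T .
\end{equation}
Up to a constant, the same bound holds for $N$, and for any spectral projection of $\beta$. Define
$$\K f(t)=-\int_0^tc\Delta e^{c(t-s)\Delta}f(s)\,ds .$$
The kernel $c\omega e^{-c\omega s}$ has mass at most one. By the spectral theorem and Young's inequality, $\K$ has norm at most one on $L^2([0,T];L^2(\Omega))$ and on $L^2([0,T];\ell^2(\Z^2))$.

\begin{lem}[Stability]\label{L:stab}
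There is $p\in(2,3]$ such that the following holds for $r\in\{2,p\}$. Let $u,\tilde u$ be jointly stationary, with finite norms $\|\cdot\|_r$, and suppose that
$$u=m+\int_0^\cdot\Delta\varphi(u)\,ds+R,\qquad \tilde u=m+\int_0^\cdot\Delta\tilde\varphi(\tilde u)\,ds+\tilde R .$$
Then
$$\|u-\tilde u\|_r\le C\big(\|Z[R]-Z[\tilde R]\|_r+\sup|\varphi-\tilde\varphi|\big).$$
If $\tilde\varphi=\varphi$ and $R-\tilde R\in C([0,T];\ell^2)$, the same bound holds pathwise for the norm of $L^2([0,T];\ell^2)$.
\end{lem}

\begin{proof}
Let $\chi(\xi)=\xi-\varphi(\xi)/c$. Since $\varphi$ is a gradient, Assumption \ref{A:W} shows that $\chi$ has Lipschitz constant $\varrho=(\Lambda-\lambda)/(\Lambda+\lambda)<1$. Variation of constants gives $u=m+Z[R]+\K\chi(u)$. Hence
$$u-\tilde u=Z[R]-Z[\tilde R]+\K\big(\chi(u)-\chi(\tilde u)\big)+c^{-1}\K\big(\tilde\varphi(\tilde u)-\varphi(\tilde u)\big).$$
For $r=2$ we absorb the second term into the left side. The same works in $L^2([0,T];\ell^2)$, because the equation for $u-\tilde u$ is Lipschitz in $\ell^2$, so that $u-\tilde u\in C([0,T];\ell^2)$.

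For $r>2$ we use Lamberton's theorem \cite{La}: a bounded analytic semigroup on $L^2$ that is contractive on all $L^r$, $1\le r\le\infty$, has maximal $L^r$-regularity for $1<r<\infty$, with a constant independent of $T$. Thus $\K$ is bounded on $L^4([0,T]\times\Omega)$, uniformly in $T$. By the Riesz--Thorin theorem, its norm on $L^p([0,T]\times\Omega;\R^n)$ is at most $1+o(1)$ as $p\downarrow2$. We choose $p$ so that $\varrho$ times this norm is less than one, and absorb as before.
\end{proof}

\subsection{Decomposition into frequency bands}\label{S:bands}

Fix $J\in\mathbb N$ and put
$$\delta=Q/J,\qquad M=\log T,\qquad a_0=M^3/T,\qquad a_j=a_0\,(8/a_0)^{j/J}\quad(1\le j\le J).$$
Let $\beta^j$ be the spectral projection of $\beta$ onto the band $\{a_{j-1}<\omega\le a_j\}$. The fields $\beta^1,\dots,\beta^J$ are jointly Gaussian and uncorrelated, hence independent.

By Lemma \ref{L:stab} and \eqref{E:F2}, deleting the noise with $\omega\le a_0$ changes $u$ by $O(\sigma\sqrt{\log M})=o(1)$ in the norm $\|\cdot\|$. \emph{Until the end of Step 1 in Section \ref{S:SPDE}, $u$ denotes the solution driven by $\sigma(\beta^1+\dots+\beta^J)$.}

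Let $\G_j$ be generated by the entire paths of $\beta^1,\dots,\beta^j$, with $\G_0$ trivial. Define the stationary fields
$$X^j=\E[u\mid\G_j],\qquad Y^j=\E[\varphi(u)\mid\G_j].$$
Then $X^0=m$, $X^J=u$ and $Y^J=\varphi(u)$. Since the bands are independent, $X^j(t)$ and $Y^j(t)$ depend only on the noise up to time $t$.

Let $\hat\beta$ be an independent copy of $\beta$. For a given $j\ge1$, let $\hat u$ be the solution obtained by replacing $\beta^j$ with $\hat\beta^j$. We consider two pairs of fields:
\begin{equation}\label{E:pairs}
(w,y)=(X^j-X^{j-1},\,Y^j-Y^{j-1}),\qquad (\bar w,\bar y)=(u-\hat u,\,\varphi(u)-\varphi(\hat u)).
\end{equation}
Note that $(w,y)=\E[(\bar w,\bar y)\mid\G_j]$, and that
\begin{equation}\label{E:lin}
dw=\Delta y\,dt+\sigma\,d\beta^j,\qquad d\bar w=\Delta\bar y\,dt+\sigma\,d(\beta^j-\hat\beta^j),\qquad w(0)=\bar w(0)=0 .
\end{equation}
The linear solutions are Gaussian. So Lemma \ref{L:stab}, \eqref{E:F1} and \eqref{E:short} give
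\begin{equation}\label{E:mom}
\|u\|_p\le C,\qquad \|w\|_p+\|y\|_p+\|\bar w\|_p+\|\bar y\|_p\le C\sqrt\delta .
\end{equation}

We extend all fields to $t<0$ by their initial values, and write $\T_{h,z}f(t,x)=f(t-h,x+z)$.

\begin{lem}[Slow variation]\label{L:slow}
For $0\le i\le J$, $0\le h\le T$ and $z\in\Z^2$,
$$\|\T_{h,z}X^i-X^i\|^2+\|\T_{h,z}Y^i-Y^i\|^2\le C\sigma^2\Big(1+\log\big(1+a_i(h+|z|^2)\big)\Big)+\frac{Ch}T .$$
\end{lem}

\begin{proof}
Write $\T=\T_{h,z}$, and let $\beta^{\le}$ and $\beta^{>}$ be the sums of the bands with index at most $i$ and larger than $i$. The field $\T u$ solves the equation with noise $\sigma(\T\beta^{\le}+\T\beta^{>})$. The field
$$\tilde\beta^{>}=\hat\beta^{>}(\cdot\wedge h)+\T\beta^{>}$$
has the law of $\beta^{>}$ and is independent of $\G_i$. Hence the solution $\tilde u$ with noise $\sigma(\beta^{\le}+\tilde\beta^{>})$ satisfies $\E[\tilde u\mid\G_i]=X^i$ and $\E[\varphi(\tilde u)\mid\G_i]=Y^i$. By Jensen's inequality and Lemma \ref{L:stab}, the left side in the statement is at most
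$$C\|\T u-\tilde u\|^2\le C\sigma^2\|\T Z[\beta^{\le}]-Z[\beta^{\le}]\|^2+C\sigma^2\|Z[\hat\beta^{>}(\cdot\wedge h)]\|^2 .$$
The last term is at most $Ch/T$ by \eqref{E:short}. Each Fourier mode of $Z[\beta^{\le}]$ is an Ornstein--Uhlenbeck process with rate $c\omega$, started from zero. So the first term is at most $C\sigma^2\int_{\omega\le a_i}\big((h+|z|^2)\wedge\omega^{-1}\big)dk$, and \eqref{E:F2} applies.
\end{proof}

For the band $j$ we now set
$$a=a_{j-1},\qquad b=a/M,\qquad L^2=M^2/a,\qquad G=(b-\Delta)^{-1},\qquad P=bG .$$
Then $L^2b=M$ and $L^2\le T/M$. The operator $P$ is convolution with a symmetric, exponentially decaying probability kernel $P(z)$, and $\sum_z|z|^2P(z)=4/b$. Also $\Delta G=P-1$, and $\Delta P$ has norm at most $b$.

\begin{lem}[Small spatial averages]\label{L:avg}
$\|Pw\|\le\|P\bar w\|=o(1)$.
\end{lem}

\begin{proof}
The first inequality is Jensen's. Put $h=1/a$ and $v(t)=h^{-1}\int_{t-h}^tP\bar w(s)\,ds$. By \eqref{E:lin}, \eqref{E:F1} and \eqref{E:mom},
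$$\|P\bar w-v\|\le hb\,\|\bar y\|+C\sigma\Big(h\int_{\omega>a}\frac{b^2}{\omega^2}\,dk\Big)^{1/2}\le\frac CM .$$

Fix $t\le T$. Each component of $v(t,0)$ has the form $F(\beta^j)-F(\hat\beta^j)$. Here $F$ is the pairing of a component of $u$ with the function $g(s,x)=h^{-1}\1_{[(t-h)^+,t]}(s)P(x)$, and the other bands are held fixed. We have
$$\|g\|^2_{L^2([0,T];\ell^2)}\le\frac1h\int\frac{b^2}{(\omega+b)^2}\,dk\le Cab .$$
A Cameron--Martin shift of $\beta^j$ of norm one has the form $\int_0^\cdot\gamma\,ds$, where $\gamma$ is a unit vector of $L^2([0,T];\ell^2)$ with spectrum in $\{\omega>a\}$. It changes the linear solution by at most $\sigma/(ca)$ in $L^2([0,T];\ell^2)$. By the last part of Lemma \ref{L:stab}, it changes $F$ by at most $C\sigma\sqrt{b/a}$.

The Gaussian Poincar\'e inequality \cite[Chapter 5]{Bo} states that a functional which is Lipschitz along the Cameron--Martin space has variance at most the square of its Lipschitz constant. Applying it conditionally on the other bands gives $\|v\|^2\le C\sigma^2/M$.
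\end{proof}

\subsection{The conditional two-point identity}

The noise in the band $j$ enters the identity through
$$\Gamma_j(x)=\sigma^2\int_{a_{j-1}<\omega\le a_j}\frac{\cos(k\cdot x)}{\omega+b}\,dk .$$

\begin{lem}\label{L:Gamma}
$\Gamma_j(0)\to2\delta$, and $|\Gamma_j(x)|\le C\sigma^2$ whenever $a_{j-1}|x|^2\ge1$.
\end{lem}

\begin{proof}
By \eqref{E:F1}, replacing $\omega+b$ with $\omega$ changes the integral by $O(1/M)$, and the first claim follows. Next, $\1_{(a_{j-1},a_j]}(\omega)/\omega$ differs from $(e^{-\omega/a_j}-e^{-\omega/a_{j-1}})/\omega$ by $O(1)$ in $L^1(dk)$. The Fourier coefficient of the latter function at $x$ is
$$\int_{1/a_j}^{1/a_{j-1}}p_s(x)\,ds\le \frac{C}{a_{j-1}|x|^2}.\qedhere$$
\end{proof}

We call $\Psi$ a \emph{weight} for the band $j$ if
$$\Psi(t,x)=\psi\Big(\big(X^i(t,x),\,Y^i(t,x),\,X^i(t,x+x_T),\,Y^i(t,x+x_T)\big)_{0\le i<j}\Big)$$
for a bounded Lipschitz function $\psi$ that does not depend on $T$. We write $f_x$ for the field $f(\cdot,\cdot+x)$.

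\begin{prop}\label{P:key}
For every weight $\Psi$ and all $x,x'\in\{0,x_T\}$,
$$\big\<\Psi\,(y_x\otimes w_{x'}+w_x\otimes y_{x'})\big\>=\Gamma_j(x-x')\,\<\Psi\>\,I+o(1).$$
The same holds for $(\bar w,\bar y)$, with $2\Gamma_j$ in place of $\Gamma_j$.
\end{prop}

\begin{proof}
The two cases are identical, and we treat the first. Constants in this proof may depend on $\psi$.

\textbf{Step 1: Smoothing the weight.} Let $\vartheta$ be the convolution square of the uniform distribution on $\{z\in\Z^2:|z|_\infty\le L/4\}$. Put
$$\Theta(t,\cdot)=\Big(1\wedge\frac{T-t}{L^2}\Big)\,\frac1{L^2}\int_0^{L^2}\sum_z\vartheta(z)\,\T_{h,z}\Psi(t,\cdot)\,dh,\qquad 0\le t\le T .$$
This field is stationary, bounded and $\G_{j-1}$-measurable. It vanishes at $t=T$ and satisfies
$$|\nabla_e\Theta|\le C/L,\qquad |\Delta\Theta|+|\partial_t\Theta|\le C/L^2 .$$
For $i<j$ we have $a_iL^2\le M^2$, and $L^2/T\le1/M$. Since $\sigma^2\log M\to0$, Lemma \ref{L:slow} gives $\|\Theta-\Psi\|=o(1)$. By \eqref{E:mom}, the products of $w$ and $y$ are bounded in $L^{p/2}$, and $p>2$. It therefore suffices to prove the claim with $\Theta$ in place of $\Psi$.

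\textbf{Step 2: Evolution of the two-point function.} Let $g=Gw_{x'}$. Use the filtration generated by $\G_{j-1}$ and by $\beta,\hat\beta$ up to time $t$. The field $\beta^j$ is Brownian in this filtration, and $w,y,\Theta$ are adapted. By \eqref{E:lin} and It\^o's formula for $\Theta\,w_x\otimes g$ on $[0,T]$,
\begin{equation}\label{E:Ito}
0=\<\partial_t\Theta\;w_x\otimes g\>+\<\Theta\,\Delta y_x\otimes g\>+\<\Theta\,w_x\otimes G\Delta y_{x'}\>+\Gamma_j(x-x')\<\Theta\>I .
\end{equation}
The spectral theorem gives $\|g\|\le\|w\|/b$ and $\|\nabla_eg\|\le\|w\|/\sqrt b$. So the first term of \eqref{E:Ito} is $O(1/(L^2b))=O(1/M)$.

In the second term we move $\Delta$ onto $\Theta g$. We have
$$\Delta(\Theta g)-\Theta\Delta g=(\Delta\Theta)g+\sum_{|e|=1}\nabla_e\Theta\,\nabla_eg ,$$
and this field has norm $O(M^{-1/2})$. As $\Delta g=Pw_{x'}-w_{x'}$, Lemma \ref{L:avg} shows that the second term equals $-\<\Theta\,y_x\otimes w_{x'}\>+o(1)$.

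Since $P$ is self-adjoint, the third term equals $-\<\Theta\,w_x\otimes y_{x'}\>+\<P(\Theta w_x)\otimes y_{x'}\>$. Moreover,
$$\|P(\Theta w_x)-\Theta Pw_x\|\le\frac CL\sum_z|z|P(z)\,\|w\|\le\frac{C}{L\sqrt b}=\frac C{\sqrt M}.$$
By Lemma \ref{L:avg} again, the third term is $-\<\Theta\,w_x\otimes y_{x'}\>+o(1)$. Substituting into \eqref{E:Ito} completes the proof.
\end{proof}

\subsection{Identification of the limit}\label{S:ident}

Consider the values of $(X^j,Y^j)_{0\le j\le J}$ at $(t,0)$ and at $(t,x_T)$, as one random vector under $T^{-1}dt\otimes\P$. By \eqref{E:mom} it is bounded in $L^p$. Take any subsequential limit in law as $T\to\infty$, and denote it by $(X_j,Y_j,X'_j,Y'_j)_{0\le j\le J}$. Let $(\F_j)$ be its natural filtration, and write $\E_j=\E[\,\cdot\mid\F_{j-1}]$. Denote the increments by $w_j,y_j,w'_j,y'_j$. Put
$$q_j=Q-j\delta,\qquad j_-=\big(\lceil(1-\alpha)J\rceil-1\big)^+,\qquad j_+=J\wedge(j_-+2).$$
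Then $q_{j_+}\le\alpha Q\le q_{j_-}\le q_{j_+}+2\delta$.

\begin{lem}\label{L:limit}
The limit is a martingale in $L^p$. It satisfies $X_0=m$, $Y_J=\varphi(X_J)$, and
\begin{gather}
\E|w_j|^p\le C\delta^{p/2},\qquad \E_j|w_j|^2\le C\delta,\label{E:b}\\
\E_j[w_j\otimes y_j+y_j\otimes w_j]=2\delta I .\label{E:c}
\end{gather}
The same holds for the primed variables. Moreover, $X_j=X'_j$ for $j\le j_-$, and
\begin{equation}\label{E:d}
\E_j[w_j\otimes y'_j+y_j\otimes w'_j]=0\qquad\text{for }j>j_+ .
\end{equation}
\end{lem}

\begin{proof}
All terms of degree at most two are uniformly integrable. So identities and inequalities tested against weights pass to the limit, and they determine conditional expectations given $\F_{j-1}$. This gives the martingale property. The first bound in \eqref{E:b} follows from \eqref{E:mom}, and \eqref{E:c} follows from Proposition \ref{P:key} and Lemma \ref{L:Gamma}.

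Let $\Psi\ge0$ be a weight and $x\in\{0,x_T\}$. Jensen's inequality, the monotonicity of $\varphi$, and the trace of Proposition \ref{P:key} for $(\bar w,\bar y)$ give
$$\lambda\<\Psi|w_x|^2\>\le\lambda\<\Psi|\bar w_x|^2\>\le\<\Psi\,\bar w_x\cdot\bar y_x\>=2n\delta\<\Psi\>+o(1).$$
This yields the second bound in \eqref{E:b}.

Finally, $a_j=T^{-1+j/J+o(1)}$. If $1\le j\le j_-$, then $a_j|x_T|^2\to0$, and Lemma \ref{L:slow} gives $X_j=X'_j$. If $j>j_+$, then $a_{j-1}|x_T|^2\to\infty$, so $\Gamma_j(x_T)\to0$ and \eqref{E:d} follows.
\end{proof}

For the next lemma we impose a regularity condition, which is removed in Section \ref{S:SPDE}:
\begin{equation}\label{E:smooth}
\text{all derivatives of $\Phi$ of order at least one are bounded on $[0,Q]\times\R^n$.}
\end{equation}
Put $H_j=H(q_{j-1},X_{j-1})$ and $z_j=y_j-H_jw_j$, and define $H'_j,z'_j$ in the same way.

\begin{lem}[Closure]\label{L:BG}
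Suppose \eqref{E:smooth} holds and $J$ is large. Then $\sum_j\E|z_j|^2\le C\delta^{(p-2)/2}$, and
\begin{equation}\label{E:cov}
\sum_{j=1}^J\E\big|\E_j[w_j\otimes w_j]-\delta H_j^{-1}\big|+\sum_{j>j_+}\E\big|\E_j[w_j\otimes w'_j]\big|\le C\delta^{(p-2)/4}.
\end{equation}
The same bounds hold with the two copies exchanged.
\end{lem}

\begin{proof}
\textbf{Step 1: Covariance of the increments.} Let $V_j=\E_j|z_j|^2$ and $S_j=\E_j[w_j\otimes w_j]-\delta H_j^{-1}$. By \eqref{E:c},
$$H_jS_j+S_jH_j=-\E_j[w_j\otimes z_j+z_j\otimes w_j].$$
For symmetric matrices $H,H'\ge\lambda I$ and any matrix $S$, we have $|HS+SH'|\ge2\lambda|S|$. Hence \eqref{E:b} and the Cauchy--Schwarz inequality give
\begin{equation}\label{E:S}
|S_j|\le C\sqrt{\delta V_j}.
\end{equation}
In the same way, \eqref{E:d} gives, for $j>j_+$ and $V'_j=\E_j|z'_j|^2$,
\begin{equation}\label{E:S'}
\big|\E_j[w_j\otimes w'_j]\big|\le C\sqrt{\delta V_j}+C\sqrt{\delta V'_j}.
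\end{equation}

\textbf{Step 2: Comparison with the flow.} Let $e_j=Y_j-\Phi(q_j,X_j)$. Then $e_J=0$ and $e_j=e_{j-1}+z_j-r_j$, where
$$r_j=\Phi(q_j,X_j)-\Phi(q_{j-1},X_{j-1})-H_jw_j .$$
By \eqref{E:smooth}, $|r_j|\le C(\delta+|w_j|\wedge|w_j|^2)$. Hence $\E|r_j|^2\le C\delta^{p/2}$. Taylor's formula and \eqref{E:Phi} give
$$r_j=\tfrac12D^2\Phi(q_{j-1},X_{j-1}):\big(w_j\otimes w_j-\delta H_j^{-1}\big)+\varpi_j,$$
where
\begin{equation}\label{E:rem}
|\varpi_j|\le C\big(\delta^2+\delta|w_j|+|w_j|^2\wedge|w_j|^3\big).
\end{equation}
Put $U_j=\E_j|\varpi_j|$. The two bounds in \eqref{E:b} give $\E U_j\le C\delta^{p/2}$ and $U_j\le C\delta$. Therefore $\E U_j^2\le C\delta^{1+p/2}$. By \eqref{E:S}, we also have $|\E_jr_j|\le C\sqrt{\delta V_j}+U_j$.

\textbf{Step 3: Backward Gronwall inequality.} Since $\E_jz_j=0$,
\begin{align*}
\E|e_j|^2&=\E|e_{j-1}|^2-2\E[e_{j-1}\cdot\E_jr_j]+\E|z_j-r_j|^2\\
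&\ge\E|e_{j-1}|^2-\Big(C\delta\,\E|e_{j-1}|^2+\tfrac14\E V_j+\delta^{-1}\E U_j^2\Big)+\tfrac12\E|z_j|^2-\E|r_j|^2\\
&\ge(1-C\delta)\,\E|e_{j-1}|^2+\tfrac14\E|z_j|^2-C\delta^{p/2}.
\end{align*}
We iterate from $e_J=0$ and use $J\delta=Q$. This gives $\max_j\E|e_j|^2\le C\delta^{(p-2)/2}$. Summing the same inequality over $j$ then gives $\sum_j\E|z_j|^2\le C\delta^{(p-2)/2}$. Finally,
$$\sum_j\E\sqrt{\delta V_j}\le\Big(Q\sum_j\E|z_j|^2\Big)^{1/2}.$$
The same argument applies to the primed variables, and \eqref{E:cov} follows from \eqref{E:S} and \eqref{E:S'}.
\end{proof}

\subsection{Proof of Theorem \ref{T:SPDE}}\label{S:SPDE}

By Lemma \ref{L:stab}, the solution is bounded in the norm $\|\cdot\|_p$. So we may assume that $f$ is smooth and bounded, with bounded derivatives.

\textbf{Step 1: The regular case.} Suppose \eqref{E:smooth} holds. Define $F_2(q,\xi,\xi')$ for $q\in[0,\alpha Q]$, and $F_1(q,\xi)$ for $q\in[\alpha Q,Q]$, by the Kolmogorov equations
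\begin{align*}
\partial_qF_2&=\tfrac12H(q,\xi)^{-1}:D^2_\xi F_2+\tfrac12H(q,\xi')^{-1}:D^2_{\xi'}F_2,& F_2(0,\cdot)&=f,\\
\partial_qF_1&=\tfrac12H(q,\xi)^{-1}:D^2F_1,& F_1(\alpha Q,\xi)&=F_2(\alpha Q,\xi,\xi).
\end{align*}
Both functions have bounded derivatives, and $F_1(Q,m)=\E f(\Xi_Q,\Xi'_Q)$.

Take a subsequential limit as in Section \ref{S:ident}. We apply Taylor's formula to $F_1(q_j,X_j)$ for $j\le j_-$, and to $F_2(q_j,X_j,X'_j)$ for $j>j_+$. The first order terms have mean zero. The remainders are bounded as in \eqref{E:rem}, and their expectations add up to at most $CJ\delta^{p/2}$. By the Kolmogorov equations and \eqref{E:cov}, the remaining terms contribute at most $C\delta^{(p-2)/4}$. Thus
$$\big|\E F_1(q_{j_-},X_{j_-})-F_1(Q,m)\big|+\big|\E f(X_J,X'_J)-\E F_2(q_{j_+},X_{j_+},X'_{j_+})\big|\le C\delta^{(p-2)/4}.$$
Since $X_{j_-}=X'_{j_-}$ and $j_+-j_-\le2$, we also have
$$\E\big|F_2(q_{j_+},X_{j_+},X'_{j_+})-F_1(q_{j_-},X_{j_-})\big|\le C\sqrt\delta .$$
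So every limit point of $\<f(u,u_{x_T})\>$ lies within $C\delta^{(p-2)/4}$ of $F_1(Q,m)$. Restoring the frequencies $\omega\le a_0$ does not change these limit points. Letting $J\to\infty$ proves the theorem under \eqref{E:smooth}.

\textbf{Step 2: The general case.} Let $u^\eps$ solve \eqref{E:SPDE} with nonlinearity $\Phi(\eps,\cdot)$ and noise strength $\sigma\sqrt{1-\eps/Q}$. By Lemma \ref{L:stab} and Proposition \ref{P:flow}, $\|u-u^\eps\|\le C\sqrt\eps$, where $C$ does not depend on $\eps$.

The flow for $u^\eps$ is $W(\eps+\cdot,\cdot)$, which satisfies \eqref{E:smooth}. By Step 1, the limit for $u^\eps$ is the pair of Definition \ref{D:Xi} observed at time $Q-\eps$, with branching time $(1-\alpha)(Q-\eps)$. This pair converges in law to $(\Xi_Q,\Xi'_Q)$ as $\eps\to0$. Indeed, for each $\gamma>0$ the coefficients are bounded and Lipschitz on $[0,Q-\gamma]$, and the increments after time $Q-\gamma$ have variance at most $C\gamma$. \qed

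\subsection{Proof of Theorem \ref{T:particles}}\label{S:particles}

\textbf{Step 1: The jump noise and the minority species are negligible.} If $K<\infty$, stationarity gives
$$0\le\E A_T(0)=\kappa T-K\int_0^T\E[A_t(0)B_t(0)]\,dt .$$
Hence $\|\mu\|^2\le\kappa/K$. If $K=\infty$, then $\mu=0$.

The sum of $(p_s(x)-p_s(y))^2$ over directed edges equals $-\frac{d}{ds}\|p_s\|_{\ell^2}^2$, whose integral over $(0,\infty)$ is one. The It\^o isometry therefore gives
$$\|Z[\M]\|^2\le c^{-1}\<D_AA+D_BB\>\le C(1+\|\eta\|).$$
By \eqref{E:eta}, the linear solution associated with $\eta$ is $Z[N]+Z^{\rm err}$, where $Z^{\rm err}=Z[\M]-c^{-1}(D_A-D_B)\K\mu$. Lemma \ref{L:stab}, applied with $\tilde u=0$, yields
$$\|\eta\|\le C\sqrt{\log T}+C(1+\|\eta\|)^{1/2}.$$
Consequently
\begin{equation}\label{E:err}
\|\eta\|^2\le C\log T,\qquad \|Z^{\rm err}\|^2+\|\mu\|^2\le C\sqrt{\log T}.
\end{equation}
The same bounds hold if the sources are switched on at a later time.

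\textbf{Step 2: Replacing the injections by Gaussian noise.} Fix $\eps>0$. By the central limit theorem with second moments, there are $r\ge1$ and a coupling such that
$$\E|N_r(0)-\sqrt{2\kappa}\,\beta(r,0)|^2\le\eps r .$$
Use this coupling independently at each site and on each time block $[ir,(i+1)r]$, filling in the paths from their conditional laws. The resulting fields are jointly stationary.

Fix $t\le T$, and let $g(s,x)=p_{c(t-s)}(x)\1_{s<t}$. Let $\bar g$ be its average over the time blocks. With norms in $L^2([0,\infty);\ell^2)$, we have $\|\bar g\|^2\le\|g\|^2\le C\log T$. The Poincar\'e inequality on each block, with the block containing $t$ treated separately, gives
$$\|g-\bar g\|^2\le r+r^2\int_0^\infty\|c\Delta p_{cs}\|_{\ell^2}^2\,ds\le Cr^2 .$$
The integral of $\bar g$ against $d(N-\sqrt{2\kappa}\,\beta)$ is a sum of independent centered terms, and its variance is at most $\eps\|\bar g\|^2$. For $g-\bar g$ we use the isometries of $N$ and $\beta$ separately. Hence
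$$\|Z[N]-\sqrt{2\kappa}\,Z[\beta]\|^2\le C\eps\log T+Cr^2 .$$

Let $u$ solve \eqref{E:SPDE} with $m=0$ and $\sigma=\sqrt{2\kappa}$. Lemma \ref{L:stab} requires no adaptedness. Together with \eqref{E:err}, it gives
$$\|A-u^+\|^2+\|B-u^-\|^2\le C\big(\eps\log T+r^2+\sqrt{\log T}\big).$$
The function \eqref{E:phi} is positively homogeneous. So $u/s_T$ solves \eqref{E:SPDE} with $\sigma^2=8\pi/\log T$, which corresponds to $Q=1$. Put
$$\mathfrak m_T(t)=\E f\big(s_T^{-1}(A_t(0),B_t(0),A_t(x_T),B_t(x_T))\big),$$
and let $\mathfrak m$ be the limit claimed in the theorem. As $\eps$ is arbitrary, Theorem \ref{T:SPDE} shows that the average of $\mathfrak m_T$ over $[0,T]$ tends to $\mathfrak m$. For fixed $\gamma\in(0,1)$, the same argument applies to $[0,(1+\gamma)T]$. Subtracting, we obtain
\begin{equation}\label{E:window}
\frac1{\gamma T}\int_T^{(1+\gamma)T}\mathfrak m_T(t)\,dt\to\mathfrak m .
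\end{equation}

\textbf{Step 3: Removing the time average.} Let $t=T+h$ with $0\le h\le\gamma T$. Let $(A',B')$ be driven by the same Poisson measures as $(A,B)$, with the sources switched on at time $h$. Then $(A'_t,B'_t)$ has the law of $(A_T,B_T)$.

The linear solutions associated with $\eta$ and $\eta'$ differ by $Z[N(\cdot\wedge h)]$ and by the two error terms of Step 1. Also $\mathsf D\le|\eta-\eta'|+2\mu+2\mu'$. We apply Lemma \ref{L:stab}, \eqref{E:short} and \eqref{E:err} on $[0,t]$ to get
$$\frac1t\int_0^t\E\,\mathsf D_s(0)^2\,ds\le C\big(\gamma\log T+\sqrt{\log T}\big).$$
Since $t-h\ge t/2$, there is a deterministic $s\in[h,t]$ with
$$\E\,\mathsf D_s(0)\le C\big(\gamma\log T+\sqrt{\log T}\big)^{1/2}.$$
After time $h$ all injections are shared. By \eqref{E:L1} and stationarity, $\E\,\mathsf D_s(0)$ is then non-increasing, so the same bound holds at time $t$. Therefore
$$\sup_{T\le t\le(1+\gamma)T}|\mathfrak m_T(t)-\mathfrak m_T(T)|\le C\sqrt\gamma+o(1).$$
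Combining this with \eqref{E:window} and letting $\gamma\to0$ gives $\mathfrak m_T(T)\to\mathfrak m$. \qed

\subsection{Proof of Corollary \ref{C:constants}}\label{S:constants}

\textbf{Step 1: The self-similar flow.} The function $\theta\mapsto\I_\theta(\infty)$ is continuous and strictly increasing, and it tends to $0$ as $\theta\downarrow0$. It tends to infinity as $\theta\uparrow1$, because $k_1(z)\sim|z|/\sqrt2$ near zero. This proves that $\theta$ exists and is unique.

For $z\in\R$ put
$$r=2\theta e^{-z^2/2},\qquad s=zk_\theta(z),\qquad g=\log D_B+\I_\theta(z),\qquad \partial=k_\theta(z)\frac d{dz}.$$
Since $s^2=z^2-\theta^2(1-e^{-z^2})$, we have
$$\partial r=-rs,\qquad \partial s=1-r^2/4,\qquad \partial g=r .$$
Define $\zeta=(s-r/2)e^{-g/2}$ and $v=(s+r/2)e^{g/2}$. The three identities give $\partial\zeta=e^{-g/2}$ and $\partial v=e^{g/2}$. So $z\mapsto\zeta$ is a diffeomorphism of $\R$, and
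$$\frac{dv}{d\zeta}=e^g,\qquad \frac{dg}{d\zeta}=re^{g/2}=v-\zeta e^g>0 .$$
From now on we regard $g$ and $v$ as functions of $\zeta$. Let $\Upsilon=(g+\zeta v)/2$. Then $\Upsilon'=v$, $\Upsilon''=e^g$, and $\Upsilon-\frac12\zeta\Upsilon'=\frac12\log\Upsilon''$. Hence
$$W(q,\xi)=q\,\Upsilon(\xi/\sqrt q)$$
solves $\partial_qW=\frac12\log W''$. Its second derivative increases from $D_B$ to $D_A$, so its initial value is $\frac12D_A(\xi^+)^2+\frac12D_B(\xi^-)^2$. By uniqueness, it is the flow of Proposition \ref{P:flow}.

The equation $\zeta=0$ means $s=r/2$, which is equivalent to $z=\theta$. Therefore
\begin{equation}\label{E:at0}
\log H(1,0)=\log D_B+\I_\theta(\theta),\qquad \Phi(1,0)=2\theta e^{-\theta^2/2}\sqrt{D_B}\;e^{\I_\theta(\theta)/2}.
\end{equation}

\textbf{Step 2: The density.} Since $\E\,\Xi_1=0$, we have $\E\,\Xi_1^+=\E\,\Xi_1^-$. Then \eqref{E:meanphi} gives $(D_A-D_B)\,\E\,\Xi_1^+=\Phi(1,0)$. Theorem \ref{T:particles} shows that $\rho(t)/s_t\to\E\,\Xi_1^+$, and \eqref{E:rho} follows from \eqref{E:at0}.

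\textbf{Step 3: The volume fraction.} Differentiating \eqref{E:flow} in $q$ shows that $\log H=2\partial_qW$ solves $\partial_q\log H=(\log H)''/(2H)$. Put $\zeta_t=\Xi_t/\sqrt{1-t}$. Then $g(\zeta_t)=\log H(1-t,\Xi_t)$ is a bounded martingale on $[0,1)$, and it converges almost surely. Since $g$ is strictly increasing, $\zeta_t$ converges in $[-\infty,\infty]$.

The quadratic variation of this martingale is
$$\int_0^1\frac{g'(\zeta_t)^2}{(1-t)\,H(1-t,\Xi_t)}\,dt ,$$
and it is finite almost surely. As $g'>0$, the limit of $\zeta_t$ cannot be finite. By Chebyshev's inequality, the conditional probability of $\{\Xi_1=0\}$ given the path up to time $t$ is at most $1/(D_B\zeta_t^2)$, which tends to zero. Hence $\P(\Xi_1=0)=0$.

It follows that $g(\zeta_t)$ tends to $\log D_A$ on $\{\Xi_1>0\}$, and to $\log D_B$ on the complement. Taking expectations and using \eqref{E:at0}, we get
$$\P(\Xi_1>0)=\I_\theta(\theta)/\I_\theta(\infty).$$
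This exceeds $\frac12$, because the integrand in $\I_\theta$ is even and positive. So the centered variable $\Xi_1$ is not Gaussian. Finally, $\eta_t(0)/s_t$ converges in law to $\Xi_1$, which has no atom at zero. This gives \eqref{E:frac}. \qed

\end{document}
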